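\documentclass{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Kmin}{K_{\min}}
\newcommand{\Kmax}{K_{\max}}
\newcommand{\ps}[2]{\langle #1,#2\rangle}
\let\ve=\varepsilon
\let\vp=\varphi
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{Scal}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\inj}{inj}

\begin{document}

\title[A sphere theorem for spectrally quarter-pinched manifolds]
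{A differentiable sphere theorem for manifolds\\ with spectrally or integrally quarter-pinched curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Bour and Carron obtained optimal integral sphere theorems in dimension three from a spectral version of Hamilton's theorem. We prove a spectral version of the Brendle--Schoen sphere theorem in every dimension $n\ge4$, with the optimal constant $1/4$ and with its equality case. There is $\gamma_n>0$ such that a closed manifold on which $\gamma_n\Delta+\frac13(4\Kmin-\Kmax)$ is nonnegative is flat, locally symmetric of rank one, or diffeomorphic to a spherical space form. No bound on the curvature, the diameter or the Sobolev constant is assumed. We deduce differentiable sphere theorems under $L^{n/2}$ and $L^p$ pinching conditions for which the projective spaces realize equality.
\end{abstract}
\maketitle

\section{Introduction}

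Let $\Kmin(x)$ and $\Kmax(x)$ be the extreme sectional curvatures of a Riemannian metric $g$ at a point $x$, and set
\begin{equation}\label{eq:k}
k_g=\tfrac13(4\Kmin-\Kmax).
\end{equation}
The differentiable sphere theorem of S.~Brendle and R.~Schoen \cite{BS1,BS2} states that \textit{a closed manifold $(M^n,g)$, $n\ge4$, with $k_g\ge0$ everywhere is
\begin{itemize}
\item flat,
\item or locally isometric to a projective space,
\item or diffeomorphic to a spherical space form.
\end{itemize}}
Here and below, manifolds are connected, and a \emph{projective space} is $\bP^m(\mathbb C)$ or $\bP^m(\mathbb H)$ with $m\ge2$, or $\bP^2(\mathbb O)$, with a symmetric metric.

In low dimensions, some pointwise sphere theorems have optimal integral counterparts. A.~Chang, M.~Gursky and P.~Yang \cite{CGY} found one in dimension four, with $\bP^2(\mathbb C)$ among the borderline cases. In dimension three, V.~Bour and G.~Carron \cite{BC2} proved the following statement, in which $\Delta_g$ is the nonnegative Laplacian and $\rho_1$ is the lowest eigenvalue of the Ricci tensor: \textit{if the operator $\Delta_g+\frac12\rho_1$ is nonnegative, then $M^3$ is diffeomorphic to a flat manifold, to a spherical space form, or to a quotient of $\bS^1\times\bS^2$.} Their hypothesis holds in particular when
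\begin{equation}\label{eq:BC}
\bigl\|(\tfrac14\scal_g-\rho_1)_+\bigr\|_{L^{3/2}}\le\tfrac14Y(M,[g]),
\end{equation}
where the Yamabe constant $Y(M,[g])$ is the largest number such that
\begin{equation}\label{eq:Y}
Y(M,[g])\,\|\vp\|^2_{L^{\frac{2n}{n-2}}}\le\int_M\Bigl(\tfrac{4(n-1)}{n-2}|d\vp|^2+\scal_g\vp^2\Bigr)dv_g
\end{equation}
for all smooth functions $\vp$.

In higher dimensions, the results we know of are of two kinds. The optimal pinching theorems of \cite{BC1} give the vanishing of Betti numbers, and spectral bounds on the Ricci curvature control the fundamental group, the diameter or the volume \cite{CR,AX}. These results do not determine the manifold. Those that do, such as the theorem of E.~Chen, G.~Wei and R.~Ye \cite{CWY}, require the curvature to be close to a constant in an integral norm.

In this article we determine the manifold up to the optimal threshold.

\begin{theo}\label{thm:A}
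For every $n\ge4$ there is $\gamma_n>0$ with the following property. If $(M^n,g)$ is closed and the operator
$$\square_g=\gamma_n\Delta_g+k_g$$
is nonnegative, then
\begin{itemize}
\item either $g$ is flat,
\item or $g$ is locally isometric to a projective space,
\item or the normalized Ricci flow of $g$ converges to a metric of constant positive curvature, so that $M$ is diffeomorphic to a spherical space form.
\end{itemize}
\end{theo}

This contains the pointwise theorem, and it allows the sectional curvature to be arbitrarily negative on small sets. One consequence is the following analogue of \eqref{eq:BC}.

\begin{theo}\label{thm:B}
Let $n\ge4$ and $0<\theta\le\frac{n-2}{4(n-1)}\gamma_n$. The conclusion of Theorem~\ref{thm:A} holds for every closed $(M^n,g)$ such that
\begin{equation}\label{eq:B}
\bigl\|(\theta\scal_g-k_g)_+\bigr\|_{L^{n/2}}\le\theta\,Y(M,[g]).
\end{equation}
The projective spaces realize equality. If the inequality is strict, then $M$ is diffeomorphic to a spherical space form.
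\end{theo}

An optimal $L^p$ pinching is given in Section~\ref{sec:pinching}, and a version for the curvature operator in Theorem~\ref{thm:BW}. The constant $\gamma_n$ comes from a compactness argument and is not explicit. It cannot be arbitrary (Remark~\ref{rem:gamma}).

The proof rests on three facts. First, along the Ricci flow and as long as the curvature is small compared with $1/t$, a corrected form of the spectral inequality is preserved \emph{with no loss on the projective spaces} (Section~\ref{sec:flow}). This is the main point. The quarter-pinched cone is replaced by a strictly convex one (Section~\ref{sec:cone}), and the second Bianchi identity converts its convexity into a term that absorbs the errors. Second, a rescaled sequence of counterexamples cannot have a noncompact limit (Section~\ref{sec:open}). Third, near a projective space the corrected potential has nonpositive integral (Lemma~\ref{lem:near}). These facts are assembled in Section~\ref{sec:sphere}.

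Several tools are borrowed. The evolution of the lowest eigenvalue follows G.~Perelman's computation \cite{Pe}. Improving gradient terms with the Bianchi identity goes back to R.~Hamilton \cite{H1}. Applying the Brendle--Schoen theory to a limit of Ricci flows is the idea of P.~Petersen and T.~Tao \cite{PT}, who worked with uniformly bounded curvature.

\section{Considerations on the pinching cone}\label{sec:cone}

We write an algebraic curvature tensor on $\R^n$, $n\ge4$, as $R=sI+Z$. Here $I$ is the curvature of the unit sphere, $s=\scal/(n(n-1))$, and $Z$ belongs to the space $\cZ$ of scalar-flat tensors. We denote by $E$ the traceless Ricci tensor, by $G=\frac12\scal g-\Ric$ the Einstein tensor, and by $\nu(R)$ the least complex sectional curvature, with $\nu(I)=1$.

We call \emph{pinching function} a concave, $O(n)$-invariant function $k$, positively homogeneous of degree one, such that for some $\delta\in(0,1)$
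$$k(R+aI)=k(R)+a,\qquad k\le\nu,\qquad k\le\frac{\Kmin-\delta\Kmax}{1-\delta}.$$
The function \eqref{eq:k} is one, because weakly quarter-pinched tensors have $\nu\ge0$ \cite{BS1}. A pinching function has the form $k=s-N_0(Z)$, where $N_0$ is convex and positive away from $0$. Nonzero tensors with $k\ge0$ have $\Kmin>0$, so by compactness there is $\sigma>0$ such that
\begin{equation}\label{eq:sigma}
k(R)\ge-\sigma|R|\ \Longrightarrow\ \Kmin(R)\ge\sigma|R|.
\end{equation}
We fix $k$ and put $B_0=\{N_0\le1\}\subset\cZ$.

If $k$ is the function \eqref{eq:k}, let $\cO\subset\partial B_0$ be the set of $W\in\cZ$ such that $I+W$ is the curvature tensor of a projective space. It is a finite union of $O(n)$-orbits, and it is empty when $n$ is odd. For any other $k$ we set $\cO=\emptyset$.

Let $W\in\cO$, and let $H$ be the corresponding holonomy group: $U(m)$, $Sp(m)Sp(1)$ or $Spin(9)$. For a unit vector $e$, the Jacobi operator of $I+W$ on $e^\perp$ has two eigenspaces $F_e^-$ and $F_e^+$, with eigenvalues $\kappa_W$ and $4\kappa_W$. The group $H$ is transitive on unit vectors. The stabilizer of $e$ is transitive on the unit spheres of $F_e^-$ and $F_e^+$, which have different dimensions. Hence \emph{the $H$-invariant curvature tensors are spanned by $I$ and $W$}, and the average of $R$ over $H$ is
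\begin{equation}\label{eq:average}
\alpha_W(R)\,I+\frac{\ps ZW}{|W|^2}(I+W),\qquad\text{where}\quad\alpha_W(R)=s-\frac{\ps ZW}{|W|^2}.
\end{equation}

\begin{lem}\label{lem:corner}
For $Z\in B_0$ and $W\in\cO$, we have $|E(Z)|+|Z-W|^2\le C_n\,\alpha_W(I+Z)$.
\end{lem}
\begin{proof}
Let $S=I+Z$, $\alpha=\alpha_W(S)$ and $\kappa=\Kmin(S)$, so that $\kappa\le K_S\le4\kappa$. Let $\Sigma^\pm$ be the $H$-orbit formed by the planes $e\wedge v$ with $v\in F_e^\pm$. Set $T=S-\frac{\kappa}{\kappa_W}(I+W)$. Then $K_T=K_S-\kappa\ge0$ on $\Sigma^-$ and $K_T=K_S-4\kappa\le0$ on $\Sigma^+$. For the invariant probability measures, \eqref{eq:average} gives
$$4\int_{\Sigma^-}K_T-\int_{\Sigma^+}K_T=3\alpha.$$
Norms on a finite-dimensional space are equivalent, so $|K_T|\le C\alpha$ on $\Sigma^\pm$. Thus the diagonal blocks of the Jacobi operators of $T$ are $O(\alpha)$, and so is $\Ric(T)$. Hence $|E(Z)|+|1-\kappa/\kappa_W|\le C\alpha$.

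The function $K_S-\kappa$ is nonnegative on the Grassmannian and has bounded Hessian, so $|dK_S|^2\le C\alpha$ on $\Sigma^-$. The off-diagonal blocks are therefore $O(\sqrt\alpha)$. Since $\alpha$ is bounded, we get $|T|\le C\sqrt\alpha$, and then $|Z-W|\le C\sqrt\alpha$.
\end{proof}

\begin{lem}\label{lem:N}
Given $\eta,L>0$, there is a convex invariant function $N$ on $\cZ$, positively homogeneous of degree one and smooth away from $0$, such that:
\begin{enumerate}
\item[(i)] $\max(\frac12N_0,N_0-\eta|Z|)\le N\le N_0$, and $N=1$ on $\cO$;
\item[(ii)] the kernel of the Hessian of $N$ at $Z\ne0$ is $\R Z$;
\item[(iii)] for some $c>0$ and every $W\in\cO$, the quantity $N(Z)-\ps ZW/|W|^2$ is at least $c|Z-N(Z)W|^2/N(Z)$ for all $Z\neq0$, and at least $L|E(Z)|^2$ for $Z$ near $W$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a small $\eta'>0$, then a small $c>0$, and let $\tau=c/(6L)$. Define
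\begin{align*}
F_*(Z)&=(1-\eta')N_0(Z)-1+c|Z|^2,\\
F_W(Z)&=\frac{\ps ZW}{|W|^2}-1+c|Z-W|^2+c\Bigl(\sqrt{\tau^2+|E(Z)|^2}-\tau\Bigr),
\end{align*}
and $F=\max(F_*,\max_{W\in\cO}F_W)$. This function is invariant, and $F-c|Z|^2$ is convex. On $B_0$ we have $F_*<0$, and $F_W\le-|Z-W|^2/(2C_n)$ by Lemma~\ref{lem:corner}. So $F=0$ on $\cO$ and $F<0$ on $B_0\setminus\cO$.

Near an orbit in $\cO$, only the points $W$ of that orbit compete for the maximum. For them $F_W(Z)$ equals $(|W|^{-2}-2c)\ps ZW$ plus a term independent of $W$. The maximum is thus reached at the point of the orbit nearest to $Z$, and $F$ is smooth on a neighborhood of $\cO$.

Let $\chi$ be an invariant cutoff supported in that neighborhood and equal to $1$ near $\cO$. Let $\tilde F=\chi F+(1-\chi)(F*\psi)$, where $\psi$ is a radial mollifier. If the support of $\psi$ is small, then $\tilde F$ is smooth with positive definite Hessian, $\tilde F\ge F$, $\tilde F\le0$ on $B_0$, and $\tilde F=0$ on $\cO$.

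The gauge $N$ of the convex body $\{\tilde F\le0\}$ satisfies (ii) and $(1-\eta')N_0\le N\le N_0$, hence (i). Finally, (iii) follows from $F_W(Z/N(Z))\le0$, since $\sqrt{\tau^2+x^2}-\tau\ge x^2/(3\tau)$ for $|x|\le\tau$.
\end{proof}

We set
$$\lambda=s-N(Z),\qquad\text{so that}\quad k\le\lambda\le k+\eta|R|.$$
Independently of $N$, we fix an invariant function $D$ on $\cZ$ that is homogeneous of degree two, smooth away from $0$, and comparable to the squared distance to the cone $\{0\}\cup\R_+\cO$. It is obtained by patching that squared distance with $|Z|^2$. It is of class $C^{1,1}$, and $|dD|\le C\sqrt D$. We also view $N$ and $D$ as functions of $R$.

Along the Ricci flow, the curvature read in an evolving orthonormal frame satisfies $\cH R=Q(R)$, where $\cH=\partial_t+\nabla^*\nabla$ and $Q$ is quadratic and equivariant. For $W\in\cO$, the polar form of $Q$ satisfies
\begin{equation}\label{eq:Q}
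Q(I)=2(n-1)I,\qquad Q(I,W)=0,\qquad Q(W)=2(n-1)W.
\end{equation}
The second identity holds for all Weyl tensors \cite{BW}. The other two follow because spheres and projective spaces shrink homothetically.

\begin{rem}\label{rem:sym}
If $D=\lambda=0$ everywhere on a closed manifold, then it is flat or locally isometric to a projective space. Indeed, at each point either $R=0$ or $R=s(I+W)$ with $W\in\cO$. So the metric is Einstein, and $\nabla^*\nabla R=Q(R)-2(n-1)sR=0$.
\end{rem}

\begin{lem}\label{lem:Q}
We have $\Ric=(n-1)Ng+O(\sqrt D+|\lambda|)$ and, where $Z\ne0$,
$$d\lambda(Q(R))=4(n-1)N\lambda+O(D+\lambda^2),\qquad dD(Q(R))=O(|R|D).$$
\end{lem}
\begin{proof}
The first estimate holds because $E$ vanishes on $\cO$. Next, write $R=S+\lambda I$ with $S=NI+Z$. Then
$$d\lambda(Q(R))=a_2(Z)+\lambda a_1(Z)+2(n-1)\lambda^2,$$
where $a_2=d\lambda(Q(S))$ and $a_1=2d\lambda(Q(S,I))$ are invariant, smooth away from $0$, and homogeneous of degrees two and one. By \eqref{eq:Q} and $d\lambda(S)=0$, we have $a_2=0$ and $a_1=4(n-1)N$ on $\R_+\cO$. The gradient of $a_2$ at $W\in\cO$ is $H$-invariant, hence proportional to $W$. Since $a_2$ vanishes along $\R_+W$, this gradient is zero. So $a_2=O(D)$ and $a_1=4(n-1)N+O(\sqrt D)$.

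Finally, \eqref{eq:Q} gives $Q(R)=2(n-1)(s^2I+NZ)+O(|R|\sqrt D)$, while $dD(I)=0$ and $dD(Z)=2D$.
\end{proof}

The last lemma of this section fixes the constant $L$.

\begin{lem}\label{lem:near}
Let $k$ be the function \eqref{eq:k}. If $L=L(n)$ is large enough, then every metric that is sufficiently $C^\infty$-close to the metric of a projective space satisfies
$$\int\Bigl(\lambda+\frac{D}{|R|}\Bigr)dv\le0.$$
\end{lem}
\begin{proof}
Let $g_0$ be the symmetric metric with curvature $I+W$. By Ebin's slice theorem \cite{Eb}, after a diffeomorphism and a scaling we can assume that $g=g_0+h$, where $h$ is small in $C^2$, divergence-free, and $\int\tr h=0$. Write $|h|_2=|h|+|\nabla h|+|\nabla^2h|$. The constants below do not depend on $N$.

The linearization $E'$ of $g\mapsto E$ at $g_0$, paired with the divergence, has injective symbol. Indeed, if $h\xi=0$ and $|\xi|^2h+(\tr h)\,\xi\otimes\xi$ is a multiple of the metric, then $h=0$.

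Suppose that $h$ satisfies our two constraints and that $E'(h)=0$. By the Bianchi identity the linearized scalar curvature $\Delta\tr h-(n-1)\tr h$ is constant, hence zero. Lichnerowicz's estimate gives $\tr h=0$, so $h$ is an infinitesimal Einstein deformation. By a theorem of N.~Koiso \cite{Ko}, projective spaces have no nonzero deformation of this kind.

Elliptic theory therefore gives $\|h\|_{H^2}\le C\|E'(h)\|_{L^2}$ under the two constraints. Since $E(g)=E'(h)+O(|h|_2^2)$, we get $\int|E(g)|^2\ge c\|h\|^2_{H^2}$ for small $h$.

Use the isometry $(1+g_0^{-1}h)^{-1/2}$ to transfer the curvature $R$ of $g$ to the tangent bundle equipped with $g_0$. Then $D\le C|Z-W|^2\le C|h|_2^2$. The function $\alpha_W(R)$ vanishes for $h=0$. Its linearization is the sum of contractions of $\nabla^2h$ and of $h$ with parallel tensors. The first is a divergence, and the second is a multiple of $\tr h$ because $g_0$ is irreducible. So $\int\alpha_W(R)\,dv_g\le C\|h\|^2_{H^2}$.

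By Lemma~\ref{lem:N}(iii), $\lambda\le\alpha_W(R)-L|E|^2$. The integral in the statement is thus at most $(C-cL)\|h\|^2_{H^2}$.
\end{proof}

\section{A monotonicity result}\label{sec:flow}

In this section $g(t)$, $t\in[0,T]$, is a Ricci flow on a closed manifold $M$. Our potentials are Lipschitz and semiconcave in space-time. They are twice differentiable almost everywhere, and $\cH$ is applied to them in this pointwise sense.

\subsection{Preliminaries}

\begin{lem}\label{lem:eigen}
Let $q$ be such a potential and $\gamma>0$. Let $\mu(t)$ be the lowest eigenvalue of $\gamma\Delta+q$, and let $e^f$ be the eigenfunction for which $dm=e^{2f}dv$ has mass one. Set $\Xi=\int|\nabla^2f|^2dm$. Then $\mu$ is Lipschitz, and for almost every $t$
\begin{equation}\label{eq:mu}
\mu'\ge\int\bigl(\cH q-2\gamma\ps{\Ric}{\nabla^2f}\bigr)dm+2\gamma\,\Xi.
\end{equation}
Moreover $\int|df|^4dm\le C_n\Xi$ and $\int q^2dm\le2\mu^2+C_n\gamma^2\,\Xi$.
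\end{lem}
\begin{proof}
The function $f$ is in $W^{3,p}$ for all finite $p$, and
\begin{equation}\label{eq:f}
q-\mu=\gamma\bigl(\tr\nabla^2f+|df|^2\bigr).
\end{equation}
Integrating the divergence of $e^{2f}|df|^2\nabla f$ gives $2\int|df|^4dm\le C_n\int|\nabla^2f||df|^2dm$. The last two estimates follow.

For almost every $t$, $\mu'$ is the derivative of the Rayleigh quotient of the fixed function $e^f$. With \eqref{eq:f}, this reads
$$\mu'=\int\Bigl(\partial_tq+2\gamma\Ric(\nabla f,\nabla f)-\gamma\scal\,(\tr\nabla^2f+2|df|^2)\Bigr)dm.$$
Since $G$ is divergence-free, it is orthogonal to the Hessian of $e^{2f}$:
\begin{equation}\label{eq:bianchi}
\int\ps G{\nabla^2f+2\,df\otimes df}\,dm=0.
\end{equation}
Hence $\mu'=\int(\partial_tq-2\gamma\Ric(\nabla f,\nabla f)-2\gamma\ps\Ric{\nabla^2f})\,dm$. The singular part of $\nabla^2q$ is nonpositive, so
$$\int(\partial_tq-\cH q)\,dm\ge-2\int\ps{dq}{df}\,dm=2\gamma\int\bigl(|\nabla^2f|^2+\Ric(\nabla f,\nabla f)\bigr)dm,$$
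by \eqref{eq:f} and Bochner's formula. This proves \eqref{eq:mu}.
\end{proof}

\begin{lem}\label{lem:gain}
Assume $\eta\le\sigma$. There are $\beta>0$, depending only on $k$, and $C_1,\ve_1>0$, depending also on $N$, with the following property. If $A\ge1$ and $At|R|\le\ve_1$, then $q=\lambda+At(D-\beta\lambda^2)$ is semiconcave and
$$\cH q\ge4(n-1)N\lambda+A(D-\beta\lambda^2)-C_1(D+\lambda^2).$$
The same holds with $|Z|^2$ in place of $D$.
\end{lem}
\begin{proof}
The function $\lambda$ is semiconcave, $D$ is $C^{1,1}$, and $1-2A\beta t\lambda\ge\frac12$ if $\ve_1$ is small. So $q$ is semiconcave. Almost everywhere on $\{Z=0\}$, the derivatives of $N$ and $D$ vanish and $\cH\lambda=2(n-1)\lambda^2$, which gives the inequality there.

Where $Z\ne0$, put $S=NI+Z$ and $P=\nabla Z-dN\otimes Z/N$. The components of $P$ are tangent to the level set of $N$ through $Z$. So Lemmas~\ref{lem:N}(ii) and \ref{lem:Q} give
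$$\cH\lambda\ge c\frac{|P|^2}{|Z|}+4(n-1)N\lambda-C(D+\lambda^2).$$

We now apply the contracted Bianchi identity to
$$\nabla R=d\lambda\otimes I+dN\otimes S/N+P.$$
Since $k(S)\ge-\eta|S|$, \eqref{eq:sigma} shows that $S/N$ has sectional curvature at least $\sigma$. Its Einstein tensor is thus at least $\sigma g$, and $\operatorname{div}G=0$ yields $\sigma|dN|\le C_n(|d\lambda|+|P|)$. As $N\ge N_0/2$, we obtain $|\nabla Z|\le C(k)(|d\lambda|+|P|)$. The Hessian of $D$ is bounded, so for some $\beta=\beta(k)$ Lemma~\ref{lem:Q} gives
$$\cH D\ge-C|R|D-\beta\bigl(|d\lambda|^2+|P|^2\bigr).$$

Insert both estimates into
$$\cH q=(1-2A\beta t\lambda)\cH\lambda+2A\beta t|d\lambda|^2+At\,\cH D+A(D-\beta\lambda^2).$$
If $\beta\ve_1\le c/2$, the gradient terms have a nonnegative sum. The remaining errors, $AtN\lambda^2$ and $At|R|D$, are $O(D+\lambda^2)$. The argument applies to $|Z|^2$ as well, since Lemma~\ref{lem:Q} is then trivial.
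\end{proof}

We now fix $N$. Since $|s|\le|\lambda|+N_0$, there is $c_0=c_0(k)>0$ with $|Z|^2+\lambda^2\ge2c_0|R|^2$. We choose $\eta$ such that
\begin{equation}\label{eq:eta}
2\eta\le\sigma,\qquad8(\beta+1)\eta^2\le c_0,
\end{equation}
and we take $L$ from Lemma~\ref{lem:near}.

\subsection{The monotonicity result}

The first proposition loses nothing on projective spaces.

\begin{prop}\label{prop:sharp}
There are $A,\ve,\gamma_0>0$, depending only on $k$, with the following property. Assume that $t|R|\le\ve$ on $M\times[0,T]$, that $\gamma\le\gamma_0$, and that $\gamma\Delta+k$ is nonnegative at $t=0$. Let
$$q=\lambda+At(D-\beta\lambda^2).$$
Then $\gamma\Delta+q$ is nonnegative for all $t\in[0,T]$. Moreover,
\begin{itemize}
\item either it is positive at time $T$,
\item or $g(0)$ is flat or locally isometric to a projective space.
\end{itemize}
\end{prop}
\begin{proof}
Take $A=C_1+2$. By Lemma~\ref{lem:gain},
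$$\cH q\ge4(n-1)N\lambda+2(D+\lambda^2)-C\lambda^2.$$
Both $N|q-\lambda|$ and $|q-\lambda|^2$ are at most $C\ve(D+\lambda^2)$. So for small $\ve$
$$\cH q\ge4(n-1)Nq+D+\lambda^2-Cq^2.$$
Let $J=\int(D+\lambda^2)\,dm$. By \eqref{eq:f} and the first estimate of Lemma~\ref{lem:Q},
\begin{multline*}
\int\bigl(4(n-1)Nq-2\gamma\ps\Ric{\nabla^2f}\bigr)dm=4(n-1)\mu\int N\,dm\\
+2(n-1)\gamma\int N\bigl(\tr\nabla^2f+2|df|^2\bigr)dm+O\bigl(\gamma\sqrt{J\Xi}\bigr).
\end{multline*}
The same estimate gives $G=\frac{(n-1)(n-2)}2Ng+O(\sqrt D+|\lambda|)$. By \eqref{eq:bianchi}, the last integral is therefore $O(\sqrt{J\Xi})$. Lemma~\ref{lem:eigen} now yields, for small $\gamma$,
$$\mu'\ge J+(2\gamma-C\gamma^2)\,\Xi-C\gamma\sqrt{J\Xi}-C'|\mu|\ge\tfrac12J-C'|\mu|.$$
Here $C$ depends only on $k$, while $C'$ may depend on the flow.

At $t=0$ we have $q=\lambda\ge k$. So $\mu(0)\ge0$, and $\mu\ge0$ on $[0,T]$. If $\mu(T)=0$, then $J=0$ for almost every $t$. By continuity $D=\lambda=0$ at $t=0$, and Remark~\ref{rem:sym} applies.
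\end{proof}

The second proposition keeps track of the complex sectional curvature.

\begin{prop}\label{prop:rough}
There are $A',\ve>0$, depending only on $k$, with the following property. For $\zeta\in(0,\frac12]$, let
$$w=\lambda+A't(|Z|^2-\beta\lambda^2),\qquad p_\zeta=\min\bigl(w,(1-\zeta)\nu+\zeta w\bigr).$$
Assume that $t|R|\le\ve$, that $\gamma$ is at most some $\gamma(k,\zeta)>0$, and that $\gamma\Delta+k$ is nonnegative at $t=0$. Then $\gamma\Delta+p_\zeta$ is nonnegative for all $t\in[0,T]$.

Moreover, if $t|R|\le\ve$ and $p_\zeta\ge0$ for all $\zeta$, then $\nu\ge0$ and $\Kmin\ge\sigma|R|$.
\end{prop}
\begin{proof}
Write $p=p_\zeta$. Once $A'$ is chosen, we take $\ve$ so small that $A'\ve\le\ve_1$ and $|w-\lambda|\le\eta|R|$. As $\nu\ge k$, we then have
$$k-\eta|R|\le p\le w\le k+2\eta|R|,\qquad|p-\lambda|\le2\eta|R|.$$
The last assertion follows from \eqref{eq:sigma} and from letting $\zeta\to0$.

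By \eqref{eq:eta}, $|Z|^2-\beta\lambda^2\ge c_0|R|^2-2(\beta+1)p^2$. So Lemma~\ref{lem:gain} gives
$$\cH w\ge(c_0A'-C)|R|^2-2(\beta+1)A'p^2,$$
with $C$ independent of $A'$.

We also have $\cH\nu\ge-C_n|R||\nu|$ (compare \cite{BCW}). Indeed, at a given point choose a complex plane whose curvature $\ell(R)$ equals $\nu$. Extended by parallel transport, $\ell(R)$ touches $\nu$ from above, so $\cH\nu\ge\ell(Q(R))$. The cone $\{\nu\ge0\}$ is invariant under $R'=Q(R)$ \cite{BS1}, so $\ell(Q(R-\nu I))\ge0$, and the claim follows.

Where $p<w$, we have $|\nu|\le2|p|+C\zeta|R|$. Almost everywhere on $\{p=w\}$, we have $\cH p=\cH w$. For $A'$ large, independently of $\zeta$, both cases give
$$\cH p\ge\zeta|R|^2-C_\zeta\,p^2.$$
The function $p$ is semiconcave, and $2\ps\Ric{\nabla^2f}\le C_n|R|^2+|\nabla^2f|^2$. So for small $\gamma$, Lemma~\ref{lem:eigen} gives $\mu'\ge-2C_\zeta\mu^2$. Since $p\ge k$ at $t=0$, we conclude that $\mu\ge0$.
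\end{proof}

\section{A nonexistence result for open manifolds}\label{sec:open}

Complete manifolds that are uniformly pinched in the PIC1 sense are flat or compact \cite{LT,DLSST}. Our limits may lie on the boundary of that cone, so we give a direct proof of the statement we need. We start with the classical argument of Toponogov and Sharafutdinov.

\begin{lem}\label{lem:inj}
Let $\cC$ be a compact subset of a complete manifold, and let $U$ be its $\ell$-neighborhood. Assume that $\Kmax\le\pi^2/\ell^2$ on $U$, and that $\cC$ is a sublevel set of a continuous function $f\colon U\to\R$ which is strictly convex along geodesics. Then $\inj\ge\ell$ on $\cC$.
\end{lem}
\begin{proof}
Among the points of $\cC$ where $\inj$ is least, let $x$ minimize $f$. If $\inj(x)<\ell$, Klingenberg's lemma gives a geodesic loop at $x$ of length $2\inj(x)$. Its midpoint $y$ satisfies $f(y)<f(x)$ and $\inj(y)\le\inj(x)$, a contradiction.
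\end{proof}

\begin{prop}\label{prop:open}
Let $(X^n,g)$, $n\ge4$, be complete, with $R$ and all its derivatives bounded. If $\nu\ge0$ and $\Kmin\ge\sigma|R|>0$, then $X$ is compact.
\end{prop}
\begin{proof}
Suppose that $X$ is not compact. Fix $o\in X$, let $r=d(o,\cdot)$, and let $b$ be the supremum of the Busemann functions of the rays from $o$. This function is convex, proper and $1$-Lipschitz, and $cr-C\le b\le r$. From every point issues a ray along which $b$ increases with unit speed. For $\rho\ge1$, set
$$\chi=e^{-b/\rho},\qquad V=\int\chi\,dv,\qquad S=\int\scal\chi\,dv.$$
The constants below do not depend on $\rho$.

\smallskip\noindent\emph{Step 1.} We claim that
\begin{equation}\label{eq:decay}
S\le C\rho^{-2}V\qquad\text{and}\qquad S=o(\rho^{n-2})\quad\text{as }\rho\to\infty.
\end{equation}
At almost every point, $b$ is twice differentiable and the above ray $\xi$ is unique. Put $\omega=\int_0^\infty\Ric(\dot\xi,\dot\xi)$. Comparing $b$ with $-d(\cdot,\xi(\ell))$ and letting $\ell\to\infty$ in the second variation formula gives $\tr\nabla^2b\ge\omega$.

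The distribution $\nabla^2b$ is a nonnegative measure, and $c\scal g\le G\le C\scal g$. Integrating the divergence of $\chi\,G\nabla b$ therefore gives $\int\omega\scal\chi\le C_2S/\rho$. The set $U=\{\omega\le2C_2/\rho\}$ thus carries at least half of $S$, and
$$S\le C\int_U\Ric(\nabla b,\nabla b)\,\chi\,dv.$$

We use the needle decomposition \cite{Kl}. Up to a null set, the maximal geodesics along which $b$ increases with unit speed partition $X$. The volume disintegrates along them with densities $h$ such that $h^{1/(n-1)}$ is concave, because $\Ric\ge0$. Here these geodesics are half-lines, so $h$ is nondecreasing. On each of them, the definition of $U$ gives
$$\int_U\Ric(\nabla b,\nabla b)\,\chi h\,db\le\frac{2C_2}\rho\sup(\chi h)\le\frac{2C_2}{\rho^2}\int\chi h\,db.$$
This proves the first estimate in \eqref{eq:decay}.

Let $\Omega$ be the union of the rays from $o$. Up to a null set it is a union of needles, and $b=r$ on $\Omega$. All other directions at $o$ have finite cut time, so $\vol(B(o,r)\setminus\Omega)=o(r^n)$ by dominated convergence. Hence $U\setminus\Omega$ contributes at most $C\rho^{-2}\int_{X\setminus\Omega}\chi=o(\rho^{n-2})$.

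Along a ray from $o$, write the volume density as $j^{n-1}$. Then $0<j\le r$, $j'(0)=1$ and $(n-1)j''\le-\Ric(\partial_r,\partial_r)j$. It follows that $\int_0^\infty\Ric(\partial_r,\partial_r)j\,dr\le n-1$. Since $\rho^{2-n}j^{n-2}\chi\le(r/\rho)^{n-2}e^{-r/\rho}$, dominated convergence shows that $\Omega$ also contributes $o(\rho^{n-2})$.

\smallskip\noindent\emph{Step 2.} Let $g(t)$, $t\in[0,T)$, be the maximal Ricci flow with bounded curvature starting at $g$. It satisfies $\nu\ge0$. We claim that $T=\infty$.

Since $e^b$ is strictly convex, Lemma~\ref{lem:inj} bounds the injectivity radius of $g$ from below. Any pointed limit of $(X,g)$ at infinity splits off a line, and is therefore flat by the pinching. So $|R|\to0$ at infinity. Under these two conditions, \cite[Theorem~1.1]{CTY} says that if $T<\infty$, the curvature stays bounded outside a compact set.

In that case some fixed ball keeps a definite volume up to time $T$. Distances do not increase, so the Bishop--Gromov inequality gives $\vol_tB_t(x,a)\ge ca^n$ for $a\le1$ and $x$ in that compact set. A blow-up at points of maximal curvature then produces a nonflat ancient solution with bounded curvature, $\nu\ge0$ and Euclidean volume growth. No such solution exists, by the extension of \cite[11.4]{Pe} in \cite[Section~4]{CW}.

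\smallskip\noindent\emph{Step 3.} Solve $\cH u=0$ with $u(0)=b$. To do so, approximate $b$ uniformly by its Riemannian convolutions \cite{GW}. By bounded geometry, these have bounded derivatives of every positive order, gradient at most $1+o(1)$, and Hessian at least $-o(1)$.

For a solution of the heat equation, $\cH|du|^2\le0$ and $\cH(\nabla^2u)_{ij}=2R_{ikjl}(\nabla^2u)_{kl}$. The last expression is nonnegative when $\nabla^2u\ge0$. By the maximum principle, the limiting solution $u$ is $1$-Lipschitz and convex, hence nondecreasing in $t$.

By Hamilton's strong maximum principle \cite{H2}, the kernel of $\nabla^2u$ is parallel for small $t>0$. It is then trivial, because $u$ is proper and the sectional curvature at $o$ is positive. The lowest eigenvalue of $\nabla^2u$ is a supersolution of the heat equation, so $u$ is strictly convex for all $t>0$.

Define $V(t)$ and $S(t)$ using $g(t)$ and $\chi=e^{-u/\rho}$. Nonnegative sectional curvature implies $2|\Ric|^2\le\scal^2$. Integrating by parts, we get
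\begin{align*}
S'&\le\int\scal\Bigl(\frac{|du|^2}{\rho^2}-\frac2\rho\tr\nabla^2u\Bigr)\chi\,dv\le\frac S{\rho^2},\\
V'&=-S-\int\frac{|du|^2}{\rho^2}\chi\,dv\ge-S-\frac V{\rho^2}.
\end{align*}
By \eqref{eq:decay}, there is a time $\tau=c\rho^2$ such that $S(t)\le2S(0)$ and $V(t)\ge V(0)/2$ for $t\le2\tau$.

By volume doubling, there is a constant $a$ such that the complement of $B=B_g(o,a\rho)$ carries at most $V(0)/4$ at time $0$. The measure $\chi\,dv$ is nonincreasing in $t$, so
\begin{equation}\label{eq:mass}
\int_B\chi\,dv\ge V(0)/4\qquad\text{for }t\le2\tau.
\end{equation}
Thus some $y\in B$ has $\scal(y,2\tau)\le8S(0)/V(0)$. Brendle's Harnack inequality \cite{Br} holds for complete flows with bounded curvature and $\nu\ge0$. It says that for $t_1<t_2$
$$t_1\scal(x,t_1)\le t_2\scal(y,t_2)\exp\Bigl(\frac{d_{t_1}(x,y)^2}{2(t_2-t_1)}\Bigr).$$
Therefore
\begin{equation}\label{eq:harnack}
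\scal(x,\tau)\le Ce^{Cr(x)^2/\rho^2}\,S(0)/V(0).
\end{equation}

\smallskip\noindent\emph{Step 4.} Since $V(0)\ge e^{-a}\vol_gB$, \eqref{eq:mass} provides a point $z$ with $u(z,\tau)\le(a+2)\rho$. As $u\ge b$, the set $\{u(\cdot,\tau)\le(a+3)\rho\}$ is contained in $B_g(o,C\rho)$. On this set the curvature of $g(\tau)$ is at most $C\rho^{-2}$, by \eqref{eq:harnack} and \eqref{eq:decay}.

Lemma~\ref{lem:inj} gives $\inj_{g(\tau)}(z)\ge c\rho$. Volumes do not increase, so $\vol_gB_g(o,C\rho)\ge c\rho^n$, and $V(0)\ge c\rho^n$. Now \eqref{eq:harnack} and the second part of \eqref{eq:decay} show that $\tau\scal(o,\tau)\to0$ as $\tau\to\infty$. But this quantity is positive and nondecreasing by the Harnack inequality, a contradiction.
\end{proof}

\begin{rem}
The link between average curvature decay and Euclidean volume growth used in Steps 3 and 4 is familiar in K\"ahler geometry. For manifolds with $\nu\ge0$ it is studied by P.-Y.~Chan and M.-C.~Lee in \cite{CL}.
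\end{rem}

\section{A sphere theorem in dimension at least four}\label{sec:sphere}

We fix $\ve$ small enough for Propositions~\ref{prop:sharp} and \ref{prop:rough}. We will decrease it finitely many times, in a way that depends only on $k$.

\begin{prop}\label{prop:limit}
Let $k$ be a pinching function and $\gamma_i\to0$. Let $(M_i^n,g_i)$ be closed and not flat, with $\gamma_i\Delta+k$ nonnegative. Assume that none of their normalized Ricci flows converges to a metric of constant positive curvature. Then, after rescaling and passing to a subsequence:
\begin{itemize}
\item the Ricci flows $g_i(t)$ exist on $[0,2]$ and satisfy $t|R|\le\ve$;
\item the universal covers of $(M_i,g_i(1))$ converge smoothly to a closed manifold $X$ with positive sectional curvature, whose holonomy group is that of a projective space.
\end{itemize}
\end{prop}
\begin{proof}
\emph{Step 1: the scale.} Since $s=k+N_0$, the hypothesis gives
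$$\int\bigl(4|d\vp|^2+\scal\vp^2\bigr)\ge\bigl(4-n(n-1)\gamma_i\bigr)\int|d\vp|^2+n(n-1)\int N_0\,\vp^2.$$
For large $i$, the lowest eigenvalue of $4\Delta+\scal$ is thus nonnegative. If it were zero, its eigenfunction would be constant and we would have $Z=0$ and $\scal=0$, that is, $g_i$ would be flat. So it is positive, and the curvature blows up in finite time \cite[Section~2]{Pe}.

Rescale so that $t=\frac12$ is the first time at which $t\max|R|=\ve/8$, and let $x_i$ realize this maximum. For small $\ve$, the doubling-time estimate shows that the flow exists on $[0,2]$ with $t|R|\le\ve$. From now on, distances refer to $g_i(1)$.

\smallskip\noindent\emph{Step 2: local limits.} Given any points $y_i\in M_i$, pull the flows back to the unit ball by $\exp_{y_i}$. By Shi's estimates, a subsequence converges smoothly to a Ricci flow defined for $t\in(0,2]$.

Fix $\zeta$. By Proposition~\ref{prop:rough}, for large $i$ the operator $\gamma_i\Delta+p_\zeta$ has a positive supersolution at each time. This supersolution lifts to the ball, so $\int(\gamma_i|d\vp|^2+p_\zeta\vp^2)\ge0$ for all $\vp$ compactly supported there. Hence the limit has $p_\zeta\ge0$ for every $\zeta$, and it satisfies
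\begin{equation}\label{eq:limit}
\nu\ge0,\qquad\Kmin\ge\sigma|R|.
\end{equation}
Since the $y_i$ are arbitrary, $\Kmin\ge-o(1)$ uniformly on $(M_i,g_i(1))$.

If the scalar curvature of a local limit is positive at one point, it is positive on the whole ball at all later times, by the strong maximum principle. Start from $(x_i,\frac12)$ and apply this along finite chains of balls, at increasing times. With \eqref{eq:limit}, we find that for each $\rho$ there is $c(\rho)>0$ such that, for large $i$,
\begin{equation}\label{eq:positive}
\Kmin(\cdot,1)\ge c(\rho)\quad\text{on }B(x_i,\rho).
\end{equation}

\smallskip\noindent\emph{Step 3: the diameters are bounded.} Otherwise a subsequence of $(M_i,g_i(1),x_i)$ converges to a noncompact Alexandrov space with nonnegative curvature. We first rule out collapsing (compare \cite{CKL}).

On the limit, the supremum of the Busemann functions of the rays from the base point is proper. So there are $\rho$ and finitely many rays $\xi_j$ such that, for all large $\ell$,
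$$\max_j\bigl(\ell-d(\cdot,\xi_j(\ell))\bigr)>1$$
on the annulus of radii $\rho$ and $\rho+4$. Choose $z_{ij}\in M_i$ converging to $\xi_j(\ell)$, and set
$$f_i=\max_j\exp\bigl(d(x_i,z_{ij})-d(\cdot,z_{ij})\bigr).$$
Then $f_i(x_i)=1$, and for large $i$ we have $f_i>1$ on the annulus of radii $\rho+1$ and $\rho+3$.

On $B(x_i,\rho+3)$, the second variation formula and \eqref{eq:positive} bound the Hessian of $d(\cdot,z_{ij})$ from above, in the barrier sense and orthogonally to a minimizing geodesic, by
$$\frac2\ell-\frac{c(\rho+4)}4+o(1).$$
Taking $\ell$ large and then $i$ large makes this negative, so $f_i$ is strictly convex on this ball. Lemma~\ref{lem:inj}, applied to $\{f_i\le1\}\cap\overline B(x_i,\rho+1)$, gives $\inj(x_i)\ge1$.

A subsequence therefore converges smoothly to a complete noncompact manifold. By \eqref{eq:limit} and \eqref{eq:positive}, this contradicts Proposition~\ref{prop:open}.

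\smallskip\noindent\emph{Step 4: holonomy.} We now have $\Kmin\ge c>0$ on $(M_i,g_i(1))$. If $\nu>0$ everywhere, the normalized flow would converge to constant curvature \cite{BS1}. So there are points $y_i$ with $\nu(y_i,1)\le0$, and the corresponding local limit has a complex plane of zero curvature at time $1$.

For a Ricci flow with $\nu\ge0$, the set of such planes is invariant under parallel transport at each interior time. This is \cite[Proposition~9]{BS2}, whose proof is local. If the restricted holonomy group were $SO(n)$, averaging over it would give $s=0$, which is false.

Positive sectional curvature rules out reducible holonomy, Ricci-flat metrics and symmetric spaces of higher rank. By Berger's classification, the holonomy is that of a projective space. In particular $n$ is even.

By the theorems of Myers and Klingenberg, the universal covers then have bounded diameter and injectivity radius bounded below. A subsequence of the lifted flows converges on a closed simply connected manifold $X$, and the same holonomy argument applies to $X$.
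\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
If the theorem fails, there are counterexamples $(M_i,g_i)$ with $\gamma_i\to0$. Apply Proposition~\ref{prop:limit} to the function \eqref{eq:k}. By Proposition~\ref{prop:sharp}, the operator $\gamma_i\Delta+q$ is \emph{positive} on $(M_i,g_i(1))$ for large $i$. The same holds on the universal cover $\widetilde M_i$, since the first eigenfunction lifts. Testing on the constant function, and then passing to the limit with arbitrary test functions, we get
\begin{equation}\label{eq:final}
\int_{\widetilde M_i}q\,dv>0\qquad\text{and}\qquad q\ge0\ \text{ on }X.
\end{equation}

At a point of $X$, let $W\in\cO$ correspond to the holonomy group $H$. The curvature operators $R$ and $I+W$ both vanish on the orthogonal complement of the Lie algebra of $H$. So \eqref{eq:average} gives $\alpha_W(R)=0$, and $Z\ne0$ since $s>0$. By Lemma~\ref{lem:N}(iii) and $q\ge0$,
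$$c'\frac D{|R|}\le c\frac{|Z-NW|^2}N\le-\lambda\le AD\le A\ve\frac D{|R|},$$
where $c'>0$ depends only on $n$. We take $A\ve<\min(c',1)$. Then $D=\lambda=0$ on $X$, and $X$ is a projective space by Remark~\ref{rem:sym}.

At time $1$ we have $q\le\lambda+D/|R|$. So Lemma~\ref{lem:near} gives $\int_{\widetilde M_i}q\,dv\le0$ for large $i$, which contradicts \eqref{eq:final}.
\end{proof}

\begin{rem}\label{rem:gamma}
Some bound on $\gamma_n$ is necessary. Attach a copy of any closed $n$-manifold, scaled by a small factor $r$, to the unit sphere. This changes $\int k_g$ by $O(r^{n-2})$. So every closed manifold carries a metric with $\int k_g>0$, and for such a metric $\gamma\Delta_g+k_g$ is positive when $\gamma$ is large.
\end{rem}

The same method gives a spectral form of the theorem of C.~B\"ohm and B.~Wilking \cite{BW}. It involves an auxiliary pinching, which can be arbitrarily weak but which we do not know how to remove.

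\begin{thm}\label{thm:BW}
Let $n\ge4$ and $\delta\in(0,1)$. Denote by $r_g$ the lowest eigenvalue of the curvature operator, normalized to be $1$ on the unit sphere, and set
$$k=\min\Bigl(r_g,\frac{\Kmin-\delta\Kmax}{1-\delta}\Bigr).$$
There is $\gamma=\gamma(n,\delta)>0$ such that, if $\gamma\Delta_g+k$ is nonnegative on a closed manifold $(M^n,g)$, then
\begin{itemize}
\item either the normalized Ricci flow converges to constant positive curvature,
\item or $k\equiv0$, and in particular the curvature operator is nonnegative everywhere.
\end{itemize}
\end{thm}
\begin{proof}
This $k$ is a pinching function. Apply Proposition~\ref{prop:limit} to counterexamples with $\gamma_i\to0$. The limit carries a parallel form of degree $j\in\{2,4,8\}$ with $j<n$. So for large $i$ the universal cover of $(M_i,g_i)$ carries a nonzero harmonic $j$-form $\omega$. As in \cite{BC1}, the Gallot--Meyer estimate \cite{GM} and Kato's inequality give
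$$0\ge\int\Bigl(\bigl|d|\omega|\bigr|^2+j(n-j)k|\omega|^2\Bigr)\ge\bigl(1-j(n-j)\gamma_i\bigr)\int\bigl|d|\omega|\bigr|^2.$$
Hence $|\omega|$ is constant and $\int k\le0$. The constants then lie in the kernel of the nonnegative operator $\gamma_i\Delta+k$. So $k\equiv0$, a contradiction.
\end{proof}

\section{Integral conditions which make $\square_g$ nonnegative}\label{sec:pinching}

We return to the function \eqref{eq:k} and pass from integral to spectral conditions as in \cite{BC2}. Write $a_n=\frac{4(n-1)}{n-2}$ and $Y=Y(M,[g])$.

\subsection{With a scale-invariant pinching}

\begin{prop}\label{prop:B}
If $0<\theta\le\gamma_n/a_n$ and \eqref{eq:B} holds, then $\square_g$ is nonnegative. If \eqref{eq:B} is strict, then $\square_g$ is positive.
\end{prop}
\begin{proof}
By \eqref{eq:Y} and H\"older's inequality,
\begin{align*}
\int\bigl(\gamma_n|d\vp|^2+k_g\vp^2\bigr)&\ge\theta\int\bigl(a_n|d\vp|^2+\scal_g\vp^2\bigr)-\int(\theta\scal_g-k_g)_+\,\vp^2\\
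&\ge\Bigl(\theta Y-\bigl\|(\theta\scal_g-k_g)_+\bigr\|_{L^{n/2}}\Bigr)\|\vp\|^2_{L^{\frac{2n}{n-2}}}.\qedhere
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Combine Proposition~\ref{prop:B} with Theorem~\ref{thm:A}. In the first two cases of that theorem $k_g=0$, so $\square_g$ is not positive and \eqref{eq:B} is not strict. A projective space is Einstein, hence a Yamabe minimizer by Obata's theorem. It therefore satisfies $\|\scal_g\|_{L^{n/2}}=Y$, which is equality in \eqref{eq:B}.
\end{proof}

\subsection{With a lower bound on the scalar curvature}

The function
$$\varrho_g=\frac{\scal_g}{n(n-1)}-k_g=N_0(Z)$$
is nonnegative and depends only on the traceless part of the curvature. Pointwise quarter-pinching reads $\varrho_g\le\scal_g/(n(n-1))$. Let $\kappa_g=\min_M\scal_g$ and $p_n=\max\bigl(\frac n2,\frac2{(n-2)\gamma_n}\bigr)$.

\begin{prop}
If $\kappa_g\ge0$, $p\ge p_n$ and
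\begin{equation}\label{eq:Lp}
\|\varrho_g\|_{L^p}\le\frac1{n(n-1)}\,Y^{\frac n{2p}}\,\kappa_g^{1-\frac n{2p}},
\end{equation}
then $\square_g$ is nonnegative.
\end{prop}
\begin{proof}
Let $\tau=\frac n{2p}$. The inequalities of H\"older and Young, with \eqref{eq:Y}, give
$$n(n-1)\int\varrho_g\vp^2\le\Bigl(Y\|\vp\|^2_{L^{\frac{2n}{n-2}}}\Bigr)^\tau\bigl(\kappa_g\|\vp\|^2_{L^2}\bigr)^{1-\tau}\le\int\bigl(\tau a_n|d\vp|^2+\scal_g\vp^2\bigr).$$
It remains to note that $\tau a_n\le n(n-1)\gamma_n$.
\end{proof}

Theorem~\ref{thm:A} then yields our last result.

\begin{thm}
Let $(M^n,g)$, $n\ge4$, be closed with nonnegative scalar curvature. If \eqref{eq:Lp} holds for some $p\ge p_n$, then
\begin{itemize}
\item either $g$ is flat,
\item or $g$ is locally isometric to a projective space,
\item or $M$ is diffeomorphic to a spherical space form.
\end{itemize}
\end{thm}

\begin{rem}
In the first two cases, equality holds in \eqref{eq:Lp} for every $p$. A strict inequality therefore forces $M$ to be a spherical space form. In even dimensions, $\bP^{n/2}(\mathbb C)$ shows that this fails for any constant larger than $\frac1{n(n-1)}$.
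\end{rem}

\begin{thebibliography}{99}
\bibitem{AX} G.~Antonelli, K.~Xu, \emph{New spectral Bishop--Gromov and Bonnet--Myers theorems and applications to isoperimetry}, arXiv:2405.08918.
\bibitem{BCW} R.~Bamler, E.~Cabezas-Rivas, B.~Wilking, \emph{The Ricci flow under almost non-negative curvature conditions}, Invent. Math. 217 (2019).
\bibitem{BW} C.~B\"ohm, B.~Wilking, \emph{Manifolds with positive curvature operators are space forms}, Ann. of Math. 167 (2008).
\bibitem{BC1} V.~Bour, G.~Carron, \emph{Optimal integral pinching results}, Ann. Sci. \'Ec. Norm. Sup\'er. 48 (2015).
\bibitem{BC2} V.~Bour, G.~Carron, \emph{A sphere theorem for three dimensional manifolds with integral pinched curvature}, Comm. Anal. Geom. 25 (2017).
\bibitem{Br} S.~Brendle, \emph{A generalization of Hamilton's differential Harnack inequality for the Ricci flow}, J. Differential Geom. 82 (2009).
\bibitem{BS1} S.~Brendle, R.~Schoen, \emph{Manifolds with $1/4$-pinched curvature are space forms}, J. Amer. Math. Soc. 22 (2009).
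\bibitem{BS2} S.~Brendle, R.~Schoen, \emph{Classification of manifolds with weakly $1/4$-pinched curvatures}, Acta Math. 200 (2008).
\bibitem{CW} E.~Cabezas-Rivas, B.~Wilking, \emph{How to produce a Ricci flow via Cheeger--Gromoll exhaustion}, J. Eur. Math. Soc. 17 (2015); arXiv:1107.0606.
\bibitem{CR} G.~Carron, C.~Rose, \emph{Geometric and spectral estimates based on spectral Ricci curvature assumptions}, J. Reine Angew. Math. 772 (2021).
\bibitem{CL} P.-Y.~Chan, M.-C.~Lee, \emph{Volume growth and gap theorem for manifolds with non-negative complex sectional curvature}, arXiv:2611.24575.
\bibitem{CGY} S.-Y.~A.~Chang, M.~Gursky, P.~Yang, \emph{A conformally invariant sphere theorem in four dimensions}, Publ. Math. IH\'ES 98 (2003).
\bibitem{CTY} A.~Chau, L.-F.~Tam, C.~Yu, \emph{Pseudolocality for the Ricci flow and applications}, Canad. J. Math. 63 (2011).
\bibitem{CWY} E.~Chen, G.~Wei, R.~Ye, \emph{Ricci flow and a sphere theorem for $L^{n/2}$-pinched Yamabe metrics}, Adv. Math. 393 (2021).
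\bibitem{CKL} B.~Chow, D.~Knopf, P.~Lu, \emph{Hamilton's injectivity radius estimate for sequences with almost nonnegative curvature operators}, Comm. Anal. Geom. 10 (2002).
\bibitem{DLSST} A.~Deruelle, M.-C.~Lee, F.~Schulze, M.~Simon, P.~Topping, \emph{PIC1 pinched manifolds are flat or compact}, arXiv:2603.22086.
\bibitem{Eb} D.~Ebin, \emph{The manifold of Riemannian metrics}, Proc. Sympos. Pure Math. 15 (1970).
\bibitem{GM} S.~Gallot, D.~Meyer, \emph{Op\'erateur de courbure et laplacien des formes diff\'erentielles d'une vari\'et\'e riemannienne}, J. Math. Pures Appl. 54 (1975).
\bibitem{GW} R.~Greene, H.~Wu, \emph{$C^\infty$ approximations of convex, subharmonic, and plurisubharmonic functions}, Ann. Sci. \'Ec. Norm. Sup\'er. 12 (1979).
\bibitem{H1} R.~Hamilton, \emph{Three-manifolds with positive Ricci curvature}, J. Differential Geom. 17 (1982).
\bibitem{H2} R.~Hamilton, \emph{Four-manifolds with positive curvature operator}, J. Differential Geom. 24 (1986).
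\bibitem{Kl} B.~Klartag, \emph{Needle decompositions in Riemannian geometry}, Mem. Amer. Math. Soc. 249 (2017).
\bibitem{Ko} N.~Koiso, \emph{Rigidity and stability of Einstein metrics: the case of compact symmetric spaces}, Osaka J. Math. 17 (1980).
\bibitem{LT} M.-C.~Lee, P.~Topping, \emph{Manifolds with PIC1 pinched curvature}, arXiv:2211.07623.
\bibitem{Pe} G.~Perelman, \emph{The entropy formula for the Ricci flow and its geometric applications}, arXiv:math/0211159.
\bibitem{PT} P.~Petersen, T.~Tao, \emph{Classification of almost quarter-pinched manifolds}, Proc. Amer. Math. Soc. 137 (2009).
\end{thebibliography}

\end{document}
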